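\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\title{Embedding $\widetilde A_2$--lattices in simple $\widetilde A_2$--lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defin}[theorem]{Definition}

\def\F{\mathbb F}
\def\cC{\mathcal C}
\def\cN{\mathcal N}
\def\At{\widetilde A_2}
\def\rk{\mathrm{rk}\,}
\def\Tr{\mathrm{Tr}}

\begin{document}
\maketitle

\begin{abstract}
In \cite{BCL} Bader, Caprace and L\'ecureux conjecture that the
lattices on exotic buildings of type $\At$ are virtually simple. We
consider the question whether a given $\At$--lattice can be enlarged
to a simple one, and we answer it for torsion--free type--rotating
lattices. We prove that any finite number of these, acting on
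buildings of arbitrary orders, embed in a single simple
$\At$--lattice, and that their buildings embed equivariantly as convex
subsets of its building. In particular, every $\At$--lattice has a
subgroup of finite index which embeds in a simple one.
\end{abstract}

\section{Introduction}

In \cite{BCL}, Bader, Caprace and L\'ecureux studied the linear
representations of {\em $\At$--lattices}, i.e. of the groups of
automorphisms of a thick locally finite building of type $\At$ having
finite stabilizers and finitely many orbits on chambers. In connection
with a problem of Kantor on finite quotients
\cite[Problem C.6.2]{Ka}, they conjectured that such a group is
virtually simple unless the building is a Bruhat--Tits building
(\cite[Conjecture 1.5]{BCL}). By the Normal Subgroup Theorem
(\cite{BFL}, \cite{LW}), the difficulty lies in ruling out finite
quotients. For products of two trees, Burger and Mozes \cite{BM}
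constructed simple lattices, and they also showed how to enlarge given
lattices to virtually simple ones. In type $\widetilde C_2$, Titz Mite
and Witzel \cite{TW} found five virtually simple lattices by a computer
search, each built around a lattice on a product of trees. These papers
give no simple lattice of type $\At$.

Here we ask for more than the existence of such a lattice, namely for
one which contains a prescribed $\At$--lattice. This is a geometric
form of the Boone--Higman problem. The recent solution \cite{OA2} of
the latter embeds every $\At$--lattice in a finitely presented simple
group, but it does not assert that this group is again a lattice. Call
an $\At$--lattice {\em type--rotating} if each of its elements induces
an even permutation of the three types of vertices, as is the case for
the uniform lattices in $PGL(3,K)$, with $K$ a non--archimedean local
field. Our result is the following.

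\begin{theorem}\label{thm:main}
Let $\Gamma_1,\dots,\Gamma_r$ be torsion--free type--rotating
$\At$--lattices on buildings $X_1,\dots,X_r$ of arbitrary orders. Then
there exist a simple $\At$--lattice $\Lambda$, acting on a building
$B$ whose order is a power of $2$, and injective homomorphisms
$\rho_i:\Gamma_i\to\Lambda$. Moreover, after multiplying the metric of
$X_i$ by a positive integer, there is a $\rho_i$--equivariant
isometric embedding of $X_i$ in $B$.
\end{theorem}

\begin{cor}\label{cor:main}
\begin{itemize}
\item[$(i)$] Every $\At$--lattice has a subgroup of finite index which
embeds in a simple $\At$--lattice.
\item[$(ii)$] For any non--archimedean local fields $K_1,\dots,K_r$,
some simple $\At$--lattice contains a uniform lattice of each group
$PGL(3,K_i)$.
\end{itemize}
\end{cor}

\section{Projective planes}

By a {\em configuration} we mean a finite incidence structure of
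points and lines in which two distinct points lie on at most one common
line. Incident point--line pairs are {\em flags}. An {\em embedding}
of a configuration in a projective plane is a pair of injective maps,
on points and on lines, taking flags to flags. Throughout the paper
$$q=2^{13},\qquad Q=q^m,\quad\mbox{with $m$ a power of $5$}.$$

We will use the following presemifields of Kantor and Williams.

\begin{theorem}{\rm\cite{KW}}\label{thm:KW}
Let $K_0\supset K_1\supset\dots\supset K_t$ be finite fields of
characteristic $2$ with $[K_0:K_t]$ odd, let $T_i=\Tr_{K_0/K_i}$ and
let $\zeta_1,\dots,\zeta_t\in K_0$. Then the biadditive product
$$x*y=xy^2+\sum_{i=1}^t\big(T_i(\zeta_ix)\,y+\zeta_i\,T_i(xy)\big)$$
on $K_0$ has no zero divisors.
\end{theorem}

Hence the sets $\{(x,x*y+c):x\in K_0\}$, with $y,c\in K_0$, are the
non--vertical lines of an affine plane on $K_0\times K_0$. These planes
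were used in \cite{EEW} to prove that every configuration embeds in a
finite projective plane. We need a version of that theorem in which the
order of the plane has a prescribed form, so we include a proof.

\begin{theorem}[cf. \cite{EEW}]\label{thm:plane}
Each configuration embeds in a projective plane of order $Q$, for
arbitrarily large values of $Q$.
\end{theorem}
\begin{proof}
Let $P$ and $L$ be the sets of points and lines, and let
$\phi_1,\dots,\phi_f$ be the flags; we may assume $f\geq1$. Take
$t=f+1$ and $K_t=\F_q$, and let all the degrees $[K_i:K_{i+1}]$ be
equal to the same power of $5$, greater than $|P||L|$ and as large as
we wish.

For $j=1,\dots,f$ choose $w_j\in K_{j+1}^*$, with
$\Tr_{K_{j+1}/K_{j+2}}(w_j)=0$ if $j<f$. Choose elements $k_{p\ell}$,
for $(p,\ell)\in P\times L$, in the kernel of $\Tr_{K_1/K_2}$ and
linearly independent over $K_2$. Put $z_{p\ell}=k_{p\ell}+w_j$ if
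$(p,\ell)=\phi_j$, and $z_{p\ell}=k_{p\ell}$ if $(p,\ell)$ is not a
flag. The degrees are odd, so $K_1=K_2\oplus\ker\Tr_{K_1/K_2}$, and
the $z_{p\ell}$ are linearly independent over $K_2$. Next choose
$x_p\in K_0$ $(p\in P)$ linearly independent over $K_1$. As the trace
form is non--degenerate, there are $y_\ell\in K_0$ $(\ell\in L)$ with
$$T_1(x_py_\ell)=z_{p\ell}\qquad\mbox{for all }(p,\ell)\in P\times L.$$
The $y_\ell$ are distinct. If $(p,\ell)=\phi_j$ and $1\leq i\leq f$,
then $T_{i+1}(x_py_\ell)$ equals $w_j$ for $i\leq j$ and $0$ for $i>j$.
These elements therefore form an invertible $f\times f$ matrix $W$
over $K_2$.

It suffices to find $\zeta_i,a_p,c_\ell\in K_0$ such that
$a_p=x_p*y_\ell+c_\ell$ for each flag $(p,\ell)$, for then we can map
$p$ to $(x_p,a_p)$ and $\ell$ to the line with parameters
$y_\ell,c_\ell$. This is possible if the additive map
$$\big((\zeta_i),(a_p),(c_\ell)\big)\longmapsto
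\Big(a_p+c_\ell+\sum_i\big(T_i(\zeta_ix_p)y_\ell+\zeta_iT_i(x_py_\ell)\big)\Big)_{(p,\ell)\ \rm flag}$$
is onto $K_0^f$. Let $(\lambda_{p\ell})\in K_0^f$ be orthogonal to its
image with respect to the absolute trace form, and put
$\lambda_{p\ell}=0$ for non--flags. Since each $T_i$ is self--adjoint,
we get
\begin{equation}\label{eq:sums}
\sum_\ell\lambda_{p\ell}=0\quad(p\in P),\qquad
\sum_p\lambda_{p\ell}=0\quad(\ell\in L),
\end{equation}
\begin{equation}\label{eq:levels}
\sum_{p,\ell}\big(x_pT_i(\lambda_{p\ell}y_\ell)+\lambda_{p\ell}T_i(x_py_\ell)\big)=0
\qquad(i=1,\dots,t).
\end{equation}
Equations (\ref{eq:levels}) for $i\geq2$ and the invertibility of $W$
give
$$\lambda_{p\ell}=\sum_{p'}\alpha(p,p',\ell)\,x_{p'},\qquad
\alpha(p,p',\ell)\in K_2.$$
Substitute this in (\ref{eq:levels}) for $i=1$. The coefficient of
$x_p$ over $K_1$ is
$$\sum_{p',\ell}\big(\alpha(p,p',\ell)+\alpha(p',p,\ell)\big)z_{p'\ell}=0,$$
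whence $\alpha(p,p',\ell)=\alpha(p',p,\ell)$. So $\alpha(p,p',\ell)=0$
unless both $p$ and $p'$ lie on $\ell$. For $p\neq p'$ there is at most
one such line, and the first equation of (\ref{eq:sums}) forces
$\alpha(p,p',\ell)=0$. Thus $\lambda_{p\ell}=\alpha(p,p,\ell)x_p$, and
the second equation of (\ref{eq:sums}) gives $\lambda_{p\ell}=0$. Hence
the map is onto.
\end{proof}

We now turn to the Desarguesian plane of order $Q$. Let
$H=\F_{Q^3}^*/\F_Q^*$, a cyclic group of odd order $Q^2+Q+1$, and let
$D\subset H$ consist of the classes of the elements of trace zero over
$\F_Q$. This is the Singer difference set \cite{Si}: it has $Q+1$
elements, and each $h\neq1$ in $H$ is equal to $dd'^{-1}$ for exactly
one pair $(d,d')\in D\times D$. The incidence graph of $PG(2,Q)$ is the
bipartite graph $\Sigma$ on two copies of $H$ in which $h$, in the
first copy, is joined to $hd$, in the second one, for each $d\in D$.
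As $Q$ is even, $D$ is closed under squaring.

Since $3\nmid m$, we have $\F_{q^3}\cap\F_Q=\F_q$, and the trace of
$\F_{Q^3}$ over $\F_Q$ restricts to that of $\F_{q^3}$ over $\F_q$.
Hence $H_0=\F_{q^3}^*/\F_q^*$ is a subgroup of $H$, and
$D_0=D\cap H_0$ is the Singer difference set of $PG(2,q)$.

\begin{theorem}{\rm\cite{GM}}\label{thm:rank}
Over a field of characteristic $2$, the incidence matrix of
$PG(2,2^n)$ has rank $3^n+1$.
\end{theorem}

For $j\geq2$, let $\Theta_j$ be the bipartite graph made of $j$
internally disjoint paths of length $3$ with the same two ends. Thus
$\Theta_2$ is a hexagon.

\begin{lemma}\label{lemma:labels}
Let $j\geq2$. The following hold for all sufficiently large $Q$.
\begin{itemize}
\item[$(i)$] There are $j$ disjoint pairs $\{d,d'\}\subset D$ such that
$dd'^{-1}$ generates $H$.
\item[$(ii)$] Let $A$ be either class of the bipartition of $\Theta_j$.
There is a map $h$ from the vertices of $\Theta_j$ to $H$ such that the
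$3j$ elements $h(a)^{-1}h(b)$, where $ab$ is an edge and $a\in A$, are
distinct and belong to $D$.
\end{itemize}
\end{lemma}
\begin{proof}
$(i)$ The pairs with this property are the edges of a graph on $D$
with $\varphi(|H|)/2$ edges and degrees at most $Q$. A maximal matching
has at least $\varphi(|H|)/(4Q)$ edges, and this number tends to
infinity with $Q$.

$(ii)$ Fix $z\in H\setminus(D\cup\{1\})$ and consider the triples
$(d_1,d_2,d_3)\in D^3$ with $d_1d_2^{-1}d_3=z$. Each element of $D$
occurs exactly once as $d_1$ and exactly once as $d_3$. It occurs at
most twice as $d_2$, because $d_1d_3$ determines $\{d_1,d_3\}$. We have
$d_2\neq d_1,d_3$, since $z\notin D$. If $d_1=d_3$, then
$z=d_1^2d_2^{-1}$ with $d_1^2\in D$, and this determines $d_1$. So at
least $Q$ triples have distinct entries, and each of them meets at most
$9$ others. For $Q\geq10j$ we can choose $j$ pairwise disjoint ones,
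one for each path of $\Theta_j$. Map the vertices of this path,
starting from the end in $A$, to $1,\ d_1,\ d_1d_2^{-1},\ z$.
\end{proof}

\section{Lattice associated with a labelled plane}

Singer groups were used as vertex stabilizers of $\At$--lattices by
Ronan \cite{Ro}, Kantor \cite{Ka} and Essert \cite{Es}. Lattices whose
building has a prescribed non--Desarguesian plane as a residue were
obtained by Caprace \cite[Proposition 7 and Remark 8]{Ca}. The
construction of this section is of the same kind, and we describe it
explicitly. All triangles are Euclidean and equilateral with side $1$,
so that the edges of a vertex link have length $\pi/3$.

\begin{defin}{\rm
A {\it labelling} of a configuration is a map $\delta$ from its flags
to $D$ such that $\ell\mapsto\delta(p,\ell)$ is injective for each
point $p$.}
\end{defin}

Let $\Pi$ be a projective plane of order $Q$. A labelling of $\Pi$
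amounts to a bijection from each pencil of lines onto $D$, and these
bijections are independent of each other. In particular, a labelling of
a configuration embedded in $\Pi$ always extends to $\Pi$.

Fix a labelling $\delta$ of $\Pi$ and a line $\ell_0$. For each point
$p$, let $H_p=\{h_p:h\in H\}$ be a copy of $H$. Let
$\Lambda=\Lambda(\Pi,\delta)$ be the group generated by the groups
$H_p$, an element $e_p$ for each point and an element $t_\ell$ for each
line, subject to the relations
\begin{equation}\label{eq:rel}
t_{\ell_0}=1,\qquad t_\ell=\delta(p,\ell)_p\,e_p\quad\mbox{for each flag }(p,\ell).
\end{equation}
For two lines $\ell,\ell'$ through $p$ we then have
\begin{equation}\label{eq:quot}
t_\ell\,t_{\ell'}^{-1}=\big(\delta(p,\ell)\,\delta(p,\ell')^{-1}\big)_p .
\end{equation}
Define a complex $B=B(\Pi,\delta)$ as follows, where $g$ ranges over
$\Lambda$ and $v,w$ are two symbols.
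\begin{itemize}
\item The vertices are the pairs $(g,v)$ and $(g,w)$ and, for each
point $p$, the cosets $gH_p$.
\item The edges are $[g,\ell]$, joining $(g,v)$ to $(gt_\ell,w)$;
$[g,p]$, joining $(g,v)$ to $gH_p$; and $[g,p]'$, joining $gH_p$ to
$(ge_p,w)$.
\item For each flag $(p,\ell)$ there is a triangle $[g,p,\ell]$ with
sides $[g,\ell]$, $[g,p]$ and $[g\,\delta(p,\ell)_p,p]'$.
\end{itemize}
The group $\Lambda$ acts on $B$ by left multiplication. The action on
triangles is free, and its orbits correspond to the flags of $\Pi$.

\begin{prop}\label{prop:building}
The complex $B$ is a building of type $\At$ and order $Q$, and
$\Lambda$ is an $\At$--lattice on $B$.
\end{prop}
\begin{proof}
Let $Y$ be the finite complex with vertices $v$, $w$ and $u_p$
($p$ a point), with one edge $vw$ for each line, edges $vu_p$ and
$u_pw$ for each point, and one triangle for each flag. The links at $v$
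and $w$ are the incidence graph of $\Pi$. The link at $u_p$ has two
vertices and $Q+1$ edges, and $\delta$ identifies it with $\Sigma/H$.
So $Y$ carries a complex of groups, with group $H$ and local
development the cone over $\Sigma$ at each $u_p$, and with trivial
groups elsewhere.

The complement of the vertices $u_p$ in $Y$ deformation retracts onto
the union of the edges $vw$, so its fundamental group is free on the
$t_\ell$, $\ell\neq\ell_0$. The fundamental group of the complex of
groups is obtained by killing, for each $p$, the kernel of
$\pi_1(\Sigma/H)\to H$. This imposes the relations (\ref{eq:quot}),
which result from (\ref{eq:rel}) by eliminating the $e_p$. Hence this
group is $\Lambda$.

All links in the local developments have girth $6$, so the complex of
groups is non--positively curved. By
\cite[Theorem III.$\mathcal C$.4.17]{BH} it is developable, i.e. each
$H_p$ injects in $\Lambda$, and its simply connected development, which
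is $B$, is CAT(0). Explicitly, the link at $(g,v)$ has vertices $[g,p]$
and $[g,\ell]$, and the link at $(g,w)$ has vertices $[ge_p^{-1},p]'$
and $[gt_\ell^{-1},\ell]$; both are the incidence graph of $\Pi$. The
link at $gH_p$ has vertices $[gh_p,p]$ and $[gh_p,p]'$, and it is
$\Sigma$. A simply connected triangle complex whose vertex links are
incidence graphs of projective planes is a building of type $\At$
(\cite[Theorem 7.3]{CL}). Finally, the action of $\Lambda$ is faithful
and cocompact, with finite stabilizers.
\end{proof}

Simplicity will be deduced from the Normal Subgroup Theorem.

\begin{theorem}{\rm\cite{BFL}, \cite[Theorem A]{LW}}\label{thm:NST}
Every non--trivial normal subgroup of an $\At$--lattice has finite
index.
\end{theorem}

The last result of this section is a standard local criterion for
convexity.

\begin{lemma}\label{lemma:convex}
Let $Z$ be a CAT(0) triangle complex in which any two edges of a vertex
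link lie on a common hexagon. Let $f:Z\to B$ map each triangle
isometrically onto a triangle, and suppose that distinct triangles with
a common edge have distinct images. Then $f$ is an isometric embedding.
\end{lemma}
\begin{proof}
Two points of a vertex link of $Z$ are joined by a shortest path of
length at most $\pi$. By the assumption on $f$, the image of this path
does not backtrack. The links of $B$ have girth $2\pi$, so the image is
again a shortest path. Hence $f$ induces isometric embeddings of the
vertex links. The same holds at interior points of edges and triangles,
where the links are unions of half--circles with common ends and are
mapped injectively. A piecewise straight path is a local geodesic if
and only if its two directions at each break point are at distance at
least $\pi$ in the link. So $f$ takes geodesics to local geodesics, and
these are geodesics since $B$ is CAT(0).
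\end{proof}

\section{Two labelled configurations}

We now introduce two kinds of labelled configurations. The presence of
the first in $(\Pi,\delta)$ forces $\Lambda$ to contain a given
lattice. The presence of the second forces one of the groups $H_p$ to
vanish in all finite quotients of $\Lambda$. In both cases the
configuration does not depend on $Q$; only the labelling does.

\subsection*{The configuration $\cC_\Gamma$}

Let $\Gamma$ be a torsion--free type--rotating $\At$--lattice on a
building $X$ of order $s$. It acts freely and cocompactly, so the
displacements of its non--trivial elements have a positive lower bound.
Subdivide each chamber of $X$ into $k^2$ equilateral triangles and
multiply the metric by $k$. We call the resulting complex $Z$, and we
choose for $k$ a multiple of $3$ so large that each non--trivial
element of $\Gamma$ moves each point of $Z$ by more than $4$.

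A vertex of $Z$ has integer barycentric coordinates $(n_0,n_1,n_2)$,
with sum $k$, with respect to the vertices of types $0,1,2$ of a chamber
of $X$ containing it. Its {\em colour} is $n_1+2n_2$ modulo $3$. A
cyclic shift of the types changes this residue by a multiple of $k$, so
$\Gamma$ preserves colours. Each triangle of $Z$ has one vertex of each
colour, and the vertices of $X$ have colour $0$. The link in $Z$ of a
vertex of $X$ is the incidence graph of a projective plane. Every other
vertex link is $\Theta_{s+1}$ or $\Theta_2$, according as the vertex
lies on an edge of $X$ or not. So $Z$ satisfies the hypothesis of Lemma
\ref{lemma:convex}.

The points of $\cC_\Gamma$ are the vertices of colour $2$ of the finite
complex $\Gamma\backslash Z$, and its lines are the edges with colours
$0$ and $1$. A point and a line are incident if they belong to a common
triangle.

\begin{lemma}\label{lemma:CGamma}
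The structure $\cC_\Gamma$ is a configuration, and its flags correspond
bijectively to the triangles of $\Gamma\backslash Z$.
\end{lemma}
\begin{proof}
Two triangles giving the same flag lift to triangles of $Z$ with a
common edge. Their vertices of colour $2$ are in the same orbit and at
distance at most $2$. So these vertices coincide, and so do the
triangles.

Suppose that $\ell$ and $\ell'$ are both incident with the points
$p\neq p'$, and lift the closed sequence $p,\ell,p',\ell',p$ to $Z$.
Its two ends are at distance at most $4$, so the lifted sequence is
closed. The two lifted triangles on $\ell$ form a rhombus. Its long
diagonal is a local geodesic, hence it is the unique geodesic between
the lifts of $p$ and $p'$. The midpoint of this geodesic is the
midpoint of the lift of $\ell$. The same is true for $\ell'$, and so
$\ell=\ell'$.
\end{proof}

Let $Q$ be large, and let $p$ be a point of $\cC_\Gamma$. The vertices
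of the link of $p$ are the edges of $\Gamma\backslash Z$ at $p$. Apply
Lemma \ref{lemma:labels}$(ii)$ to this link, with $A$ the set of edges
whose other end has colour $0$. This attaches an element $h(a)\in H$ to
each edge $a$ at $p$. If the triangle of the flag $(p,\ell)$ has sides
$\ell,a,b$, with $a\in A$, put
$$\delta(p,\ell)=h(a)^{-1}h(b).$$
This is a labelling of $\cC_\Gamma$.

\begin{theorem}\label{thm:sub}
Suppose that the labelled plane $(\Pi,\delta)$ contains $\cC_\Gamma$
with the above labelling. Then there are an injective homomorphism
$\rho:\Gamma\to\Lambda(\Pi,\delta)$ and a $\rho$--equivariant isometric
embedding $f:Z\to B(\Pi,\delta)$.
\end{theorem}
\begin{proof}
Orient each edge of $\Gamma\backslash Z$ from colour $0$ to $2$, from
$2$ to $1$, or from $0$ to $1$. With $p,\ell,a,b$ as above, put
$$c(a)=h(a)_p^{-1},\qquad c(b)=h(b)_p\,e_p,\qquad c(\ell)=t_\ell .$$
By (\ref{eq:rel}) we have $c(a)c(b)=c(\ell)$ for each triangle. Pull
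$c$ back to $Z$. Since $Z$ is simply connected, there is a map $g$ from
its vertices to $\Lambda$ such that $g(y)=g(x)c(xy)$ for each oriented
edge $xy$. This map is unique up to left multiplication by a constant.
It follows that $g(\gamma x)=\rho(\gamma)g(x)$ for a homomorphism
$\rho:\Gamma\to\Lambda$.

Consider a triangle of $Z$ over the flag $(p,\ell)$, with vertices
$x,y,z$ of colours $0,1,2$. Map it onto $[g(x),p,\ell]$, sending
$x,y,z$ to $(g(x),v)$, $(g(y),w)$, $g(z)H_p$. Since
$g(x)=g(z)h(a)_p$, the sides $xy$, $xz$, $zy$ are sent to
$$[g(x),\ell],\qquad[g(x),p],\qquad[g(z)h(b)_p,p]',$$
respectively. Each of these depends only on the side and not on the
triangle. So we obtain a map $f:Z\to B$, which is $\rho$--equivariant.

Distinct triangles of $Z$ with a common edge lie over distinct flags,
so their images are in distinct $\Lambda$--orbits. By Lemma
\ref{lemma:convex}, $f$ is an isometric embedding. In particular $f$ is
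injective, and hence so is $\rho$.
\end{proof}

\subsection*{The configuration $\cN$}

Fix a subset $S\subset\F_q$ of size $q/4$. The configuration $\cN$ is
obtained from the affine plane $AG(2,q)$ by adding a point $o$ and by
replacing, for each $c\in S$, the vertical line $x=c$ with the two
lines
$$V_c=\{(c,y):y\in S\}\cup\{o\},\qquad
V'_c=\{(c,y):y\notin S\}\cup\{o\}.$$
We give slope $\infty$ to these lines and to the remaining vertical
lines. Then each affine point lies on exactly one line of each slope.

Fix a bijection from the set of the $q+1$ slopes onto $D_0$, and let
$d(\ell)\in D_0$ correspond to the slope of $\ell$. Put
$\delta(p,\ell)=d(\ell)$ for each affine point $p$ on $\ell$. For $Q$
large, Lemma \ref{lemma:labels}$(i)$ allows us to choose distinct
labels at $o$ such that $\delta(o,V_c)\delta(o,V'_c)^{-1}$ generates
$H$ for each $c\in S$. This is a labelling of $\cN$.

In the next proof we estimate the rank of a matrix in two ways. The
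idea of obtaining such obstructions from ranks of matrices attached to
the relations of a triangle complex comes from recent work on
hyperbolic groups, see \cite{OA1}, \cite{ST} and \cite{MD}. No result
of those papers is used.

\begin{theorem}\label{thm:collapse}
Suppose that the labelled plane $(\Pi,\delta)$ contains $\cN$ with the
above labelling. Then every homomorphism from $\Lambda(\Pi,\delta)$ to
a finite group $G$ is trivial on $H_o$.
\end{theorem}
\begin{proof}
We use the same notation for elements of $\Lambda$ and for their images
in $G$. Let $R$ be the group algebra of $G\times H_0$ over $\F_q$, of
dimension $|G|(q^2+q+1)$. A square matrix $M$ over $R$ acts on columns
over $R$ by left multiplication, and $\rk M$ denotes the rank of this
$\F_q$--linear map. For each line $\ell$ of $\cN$ and each affine point
$p$, put
$$\tau_\ell=(t_\ell,d(\ell))\in G\times H_0,\qquad
\sigma_p=\sum_{\ell\ni p}\tau_\ell\in R,$$
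where the sum is over the lines through $p$ in $\cN$. By
(\ref{eq:rel}),
$$\sigma_p=\Big(\sum_{d\in D_0}(d_p,d)\Big)(e_p,1).$$
The elements $(h_p,h)$, $h\in H_0$, form a subgroup of $G\times H_0$
which is isomorphic to $H_0$ and has index $|G|$. On the span of each
of its right cosets, the first factor of $\sigma_p$ acts as an
incidence matrix of $PG(2,q)$. The second factor is invertible. Hence,
by Theorem \ref{thm:rank},
$$\rk\sigma_p=(3^{13}+1)|G|.$$

For $i\in S$, let $L_i$ be the polynomial over $\F_q$ of degree $|S|-1$
which takes the value $1$ at $i$ and vanishes on $S\setminus\{i\}$. For
an affine point $p=(x,y)$ consider the column vector
$$a_p=\big(L_i(x)L_j(y)\big)_{(i,j)\in S\times S},$$
and put $M=\sum_p\sigma_p\,a_pa_p^T$. Each matrix $a_pa_p^T$ has rank
at most $1$ over $\F_q$, so
\begin{equation}\label{eq:upper}
\rk M\leq q^2(3^{13}+1)|G|.
\end{equation}

On the other hand $M=\sum_\ell\tau_\ell A_\ell$, where $A_\ell$ is the
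sum of the matrices $a_pa_p^T$ over the affine points $p$ of $\ell$.
The entries of $a_pa_p^T$ are polynomials in $(x,y)$ of total degree at
most $4(|S|-1)=q-4$. Since $\sum_{u\in\F_q}u^n=0$ for $0\leq n<q-1$,
their sum over any line of $AG(2,q)$ is zero. Hence $A_\ell=0$ for each
line which has not been replaced, and $A_{V'_c}=-A_{V_c}$ for $c\in S$.
Also, for $p\in S\times S$ the vector $a_p$ is the standard basis
vector with index $p$. It follows that $M$ is a diagonal matrix, whose
entry with index $(c,y)\in S\times S$ is
$$\tau_{V_c}-\tau_{V'_c}=\big((g_c,1)-1\big)\,\tau_{V'_c},\qquad
g_c=t_{V_c}t_{V'_c}^{-1}.$$

By (\ref{eq:quot}), each $g_c$ generates the image of $H_o$ in $G$.
Suppose that this image has order $n\geq2$. Left multiplication by
$(g_c,1)$ permutes $G\times H_0$ in cycles of length $n$, so
$(g_c,1)-1$ has rank $(1-1/n)\dim R$. Therefore
\begin{equation}\label{eq:lower}
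\rk M\geq\frac{q^2}{16}\cdot\frac{(q^2+q+1)|G|}{2}.
\end{equation}
From (\ref{eq:upper}) and (\ref{eq:lower}) we get
$q^2+q+1\leq32(3^{13}+1)=51018368$. This is a contradiction, as
$q^2=67108864$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:main}}

Let $\cC$ be the disjoint union of
$\cC_{\Gamma_1},\dots,\cC_{\Gamma_r}$ and of two copies of $\cN$, whose
added points we call $o_1$ and $o_2$. By Theorem \ref{thm:plane}, $\cC$
embeds in a projective plane $\Pi$ of order $Q$. We take $Q$ greater
than the number of points of $\cC$, and large enough for all the above
labellings to exist.

Call a point of $\Pi$ {\em free} if it is not a point of $\cC$ and does
not lie on the line $o_1o_2$. Each line other than $o_1o_2$ contains a
free point. Extend the labelling of $\cC$ to a labelling $\delta$ of
$\Pi$ in such a way that
\begin{equation}\label{eq:free}
\delta(p,po_1)\,\delta(p,po_2)^{-1}\ \mbox{ generates $H$ for each free point $p$.}
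\end{equation}
By Proposition \ref{prop:building}, $\Lambda=\Lambda(\Pi,\delta)$ is an
$\At$--lattice on a building $B$ of order $Q$. Theorem \ref{thm:sub}
provides the required embeddings of the groups $\Gamma_i$ and of the
buildings $X_i$.

Now consider the generators of $\Lambda$ in a finite quotient. By
Theorem \ref{thm:collapse}, $H_{o_1}$ and $H_{o_2}$ become trivial. By
(\ref{eq:quot}), the elements $t_\ell$ with $\ell$ through $o_1$ or
$o_2$ are then all equal to $t=t_{o_1o_2}$. If $p$ is a free point,
(\ref{eq:quot}) and (\ref{eq:free}) show that $H_p$ becomes trivial, so
$t_\ell=t$ for each line $\ell$ through $p$. Hence $t_\ell=t$ for all
lines of $\Pi$, and $t=t_{\ell_0}=1$. For any point $p$, each element
of $H_p$ has the form $t_\ell t_{\ell'}^{-1}$, so $H_p$ becomes
trivial, and by (\ref{eq:rel}) so does $e_p$.

Thus $\Lambda$ has no non--trivial finite quotient. By Theorem
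\ref{thm:NST} it is simple.\qed

\subsection*{Proof of Corollary \ref{cor:main}}

An $\At$--lattice has finitely many conjugacy classes of elements of
finite order, since each of these elements fixes a point of the
building. So a residually finite $\At$--lattice has a torsion--free
type--preserving subgroup of finite index.

$(i)$ If $\Gamma$ is residually finite, apply Theorem \ref{thm:main} to
such a subgroup. Otherwise, the intersection $\Gamma_0$ of all
subgroups of finite index is a non--trivial normal subgroup, and it has
finite index by Theorem \ref{thm:NST}. So $\Gamma_0$ is an
$\At$--lattice without proper subgroups of finite index. By the same
theorem it is itself simple.

$(ii)$ Each $PGL(3,K_i)$ contains a uniform lattice (see \cite{BoHa}
in characteristic zero and \cite{CMSZ} in positive characteristic).
This lattice is finitely generated and linear, hence residually finite.
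Apply Theorem \ref{thm:main} to torsion--free subgroups of finite index
of these lattices.\qed

\subsection{Final Remark}

The lattices in Theorem \ref{thm:main} have to be type--rotating.
Indeed, an equivariant isometric embedding of buildings induces an
equivariant embedding of the incidence graphs of their planes at
infinity. An automorphism which is odd on types interchanges the points
and the lines at infinity, whereas an infinite simple group preserves
types. We do not know whether the theorem holds for all type--rotating
lattices with torsion. Our method would require a version of Theorem
\ref{thm:plane} which respects the action of the vertex stabilizers.
The conjecture of \cite{BCL}, which concerns all lattices on exotic
buildings, also remains open.

\end{document}
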